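# A short proof of completion invariance for the $c_2$ invariant, at every prime power

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a connected 4-regular simple graph. Yeats proved that $c_2^{(2)}(K-v)$ does not depend on the vertex $v$ when $K$ has an odd number of vertices. We give a short proof that starts from the definition of $c_2$ and uses only the matrix-tree theorem and linear algebra over a finite field. The proof needs no parity hypothesis and works for every prime power $q$.

## 1. Introduction

For a graph $G$ with a variable $a_e$ for each edge, put
$$
\Psi_G=\sum_T\prod_{e\notin T}a_e,\qquad \Phi_G=\sum_T\prod_{e\in T}a_e ,
$$
where $T$ runs over the spanning trees of $G$. Both polynomials are zero if $G$ is disconnected.

Fix a prime power $q$ and write $\mathbb F=\mathbb F_q$. If $G$ has at least three vertices, the number $[\Psi_G]_q$ of zeros of $\Psi_G$ in $\mathbb F^{E(G)}$ is divisible by $q^2$. Schnetz [Sch] defined
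$$
c_2^{(q)}(G)=[\Psi_G]_q/q^2 \bmod q .
$$

**Theorem.** *Let $K$ be a connected 4-regular simple graph, let $v,w$ be vertices of $K$, and let $q$ be any prime power. Then*
$$
c_2^{(q)}(K-v)=c_2^{(q)}(K-w).
$$

### Previous results

This *completion invariance* was conjectured by Brown and Schnetz [BS, Conjecture 4].

- Yeats [Y] proved it for $q=2$ and $|V(K)|$ odd. There, as here, $K$ is simple.
- Hu and Yeats [HY] removed the parity hypothesis for $q=2$.
- Panzer and Yeats [PY] proved it for all primes, by expressing $c_2$ through the Martin invariant. Their paper also has a separate argument for $q=2$, which is the simplest earlier proof I know.

These proofs first reduce the point count with Dodgson polynomials, following [BS]. They then use a Chevalley–Warning argument to turn it into a count of edge partitions into trees and forests. Finally they treat that count by involutions and parity arguments, or by induction with the Martin recursion.

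For $q=p^s$ with $s>1$, Esipova and Yeats [EY] related $c_2^{(q)}$ to $c_2^{(p)}$ modulo $p$. The conjecture modulo $q$ is listed as open in [PY], which mentions related work in progress with Brown. I know of no earlier proof of it.

### What is new

The proof below uses no Dodgson or spanning forest polynomials, no Chevalley–Warning theorem, no involutions and no recursion on graphs. It does not treat zero, one and two common neighbours separately. The main step counts one set of matrices in two ways, and the symmetry between $v$ and $w$ comes from the equality of row rank and column rank. Prime powers need no extra argument.

### Notation and classical input

For a polynomial $P$ in a given list of variables, let $N(P)$ be the number of points over $\mathbb F$ at which $P\neq0$. For $\Psi_G$ and $\Phi_G$ the list has one variable for every edge of $G$, whether or not that variable occurs.

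We use the two standard forms of the matrix-tree theorem (see [St, §3] and [BEK, §2]). They allow loops and parallel edges.

- $\Phi_G$ is the determinant of the weighted Laplacian with the row and column of one vertex removed. This matrix has size $|V(G)|-1$.
- For connected $G$, we have $\Psi_G=\det(C\operatorname{diag}(a)\,C^{\mathsf T})$, where the rows of $C$ are a basis of the integral cycle lattice. This matrix has size $|E(G)|-|V(G)|+1$.

Both matrices are symmetric, and their entries are linear forms in the $a_e$.

Section 2 proves completion invariance for $N(\Phi)$ modulo $q^3$. Section 3 shows that $\Phi$ may be replaced by $\Psi$.

## 2. Completion invariance for $\Phi$

**Proposition 1.** *If $v,w$ are adjacent vertices of a 4-regular simple graph $K$, then*
$$
N(\Phi_{K-v})\equiv N(\Phi_{K-w})\pmod{q^3}.
$$

Let $H=K-v-w$, let $V$ be its vertex set, and put $n=|V|$. Let $A\subseteq V$ be the set of neighbours of $v$ in $V$, and $B\subseteq V$ the set of neighbours of $w$ in $V$. Then $|A|=|B|=3$, and
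$$
\deg_H c=4-1_A(c)-1_B(c)\qquad(c\in V).
$$

Let $\mathcal M$ be the set of **invertible** symmetric $V\times V$ matrices $M$ over $\mathbb F$ such that $M_{cd}=0$ whenever $c,d$ are distinct and not adjacent in $H$. For $x\in\mathbb F^V$ and $J\subseteq V$, put
$$
\gamma(x,J)=\#\{M\in\mathcal M:\ \operatorname{supp}(Mx)\subseteq J\}.
$$

Consider the Laplacian of $K-v$ with the row and column of $w$ removed. Its off-diagonal entries are the negatives of the edge weights of $H$. Its row sum at $c$ is $a_{cw}$ if $c\in B$, and is $0$ otherwise. Every symmetric matrix with this zero pattern and with zero row sums outside $B$ arises from exactly one choice of weights. Writing $\mathbf 1$ for the all-ones vector, we get
$$
N(\Phi_{K-v})=\gamma(\mathbf 1,B). \tag{1}
$$

**Lemma 2.** *Suppose $x_c=0$. Then $\gamma(x,J)$ is divisible by $q^{\deg_H(c)-1}$. If $c\in J$, it is divisible by $q^{\deg_H(c)}$.*

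*Proof.* List $c$ first and write
$$
M=\begin{pmatrix}t&b^{\mathsf T}\\ b&M'\end{pmatrix},\qquad
x=\begin{pmatrix}0\\x'\end{pmatrix},\qquad
Mx=\begin{pmatrix}b^{\mathsf T}x'\\ M'x'\end{pmatrix}.
$$
Fix a block $M'$ with the required zero pattern and with $\operatorname{supp}(M'x')\subseteq J$. Apart from the invertibility of $M$, the entry $t$ is then free and $b$ ranges over a vector space $W$. This space consists of the vectors supported on the neighbours of $c$, subject to the single equation $b^{\mathsf T}x'=0$ if $c\notin J$.

Put $k=\dim W$. It suffices to show that $q^k$ divides the number of pairs $(t,b)\in\mathbb F\times W$ for which
$$
\det M=t\det M'-b^{\mathsf T}\operatorname{adj}(M')\,b
$$
is nonzero.

If $\det M'\ne0$, each $b$ allows $q-1$ values of $t$. This gives $(q-1)q^k$ pairs.

If $\det M'=0$, then $\operatorname{adj}(M')$ is symmetric of rank at most one. It therefore equals $\lambda uu^{\mathsf T}$ for some scalar $\lambda$ and vector $u$, and $\det M=-\lambda(u^{\mathsf T}b)^2$. This is nonzero either for no $b\in W$ or for exactly $q^k-q^{k-1}$ of them. Since $t$ is free, there are $0$ or $(q-1)q^k$ pairs. ∎

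For $I,J\subseteq V$, define
$$
Z(I,J)=\sum_{x:\ x|_I=0}\gamma(x,J).
$$
Substitute $y=Mx$. Then $Z(I,J)$ counts the pairs $(M,y)$ in which $M\in\mathcal M$, the vector $y$ is supported on $J$, and $M^{-1}y$ vanishes on $I$. Let $(M^{-1})_{I,J}$ be the submatrix of $M^{-1}$ with rows $I$ and columns $J$. By rank–nullity,
$$
Z(I,J)=\sum_{M\in\mathcal M}q^{\,|J|-\operatorname{rank}\,(M^{-1})_{I,J}}.
$$
Since $M^{-1}$ is symmetric, its $(I,J)$ and $(J,I)$ submatrices have the same rank. Hence
$$
Z(I,J)=q^{|J|-|I|}\,Z(J,I). \tag{2}
$$

*Proof of Proposition 1.* If $A=B$, then $K-v\cong K-w$ and there is nothing to prove. Assume $A\neq B$. We evaluate
$$
\Sigma=\sum_{x\text{ nowhere zero on }A}\gamma(x,B)
$$
modulo $q^3$ in two ways.

*First count.* Suppose that a vector $x$ in the sum has $x_c=0$. Then $c\notin A$, so either $\deg_H c=4$, or $c\in B$ and $\deg_H c=3$. In both cases Lemma 2 gives $q^3\mid\gamma(x,B)$.

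There remain the $(q-1)^n$ vectors $x$ with no zero entry. For such an $x$, let $D=\operatorname{diag}(x)$. The map $M\mapsto DMD$ permutes $\mathcal M$, and $(DMD)\mathbf 1=D(Mx)$ has the same support as $Mx$. So $\gamma(x,B)=\gamma(\mathbf 1,B)$, and (1) gives
$$
\Sigma\equiv(q-1)^n\,N(\Phi_{K-v})\pmod{q^3}.
$$

*Second count.* By inclusion–exclusion and (2),
$$
\Sigma=\sum_{I\subseteq A}(-1)^{|I|}Z(I,B)=\sum_{I\subseteq A}(-1)^{|I|}\,q^{3-|I|}\,Z(B,I).
$$
Choose $c\in B\setminus A$. It has degree $3$ in $H$, and every $x$ in the sum defining $Z(B,I)$ vanishes at $c$. So $q^2\mid Z(B,I)$ by Lemma 2. Only the term $I=A$ survives modulo $q^3$.

Comparing the two counts, we obtain
$$
(q-1)^n\,N(\Phi_{K-v})\equiv-Z(B,A)\pmod{q^3}. \tag{3}
$$
Exchanging $v$ and $w$ leaves $H$ and $\mathcal M$ unchanged and exchanges $A$ and $B$. By (2), $Z(A,B)=Z(B,A)$. Since $q-1$ is invertible modulo $q^3$, the proposition follows. ∎

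## 3. From $\Phi$ to $\Psi$

**Lemma 3.** *Let $L(a)$ be a symmetric $d\times d$ matrix whose entries are linear forms in $m$ variables over $\mathbb F$. If $m\ge d+3$ and $m\ge 2d+1$, then $q^3\mid N(\det L)$.*

The case $d=0$ is allowed, with $\det L=1$.

*Proof.* Give each subspace $U\subseteq\mathbb F^d$ of dimension $j$ the weight $\mu(U)=(-1)^jq^{\binom j2}$. By the $q$-binomial theorem, the weights of all subspaces of a $k$-dimensional space add up to $\prod_{i=0}^{k-1}(1-q^i)$. This is $1$ for $k=0$ and $0$ otherwise. Apply this to $\ker L(a)$ and sum over $a$:
$$
N(\det L)=\sum_{U\subseteq\mathbb F^d}\mu(U)\cdot\#\{a\in\mathbb F^m:\ L(a)U=0\}.
$$

If $\dim U\ge3$, then $q^3\mid\mu(U)$.

If $\dim U=0,1,2$, the condition $L(a)U=0$ imposes at most $0$, $d$, $2d-1$ independent homogeneous linear equations on $a$, respectively. For the last bound, take a basis $u_1,u_2$ of $U$. The identity $u_2^{\mathsf T}L(a)u_1=u_1^{\mathsf T}L(a)u_2$ is a nontrivial linear relation among the $2d$ equations.

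The corresponding terms are therefore divisible by $q^m$, $q^{m-d}$ and $q\cdot q^{m-2d+1}$. Each of these is a multiple of $q^3$. ∎

**Proposition 4.** *If $G$ has $n+1$ vertices and $2n$ edges, where $n\ge3$, then*
$$
N(\Psi_G)\equiv N(\Phi_G)\pmod{q^3}.
$$

*Proof.* Write $E=E(G)$. The polynomial
$$
P=\sum_T\ \prod_{e\notin T}s_e\prod_{e\in T}t_e
$$
is homogeneous in each pair $(s_e,t_e)$. We count in two ways the points of $\mathbb P^1(\mathbb F)^E$ at which $P\ne0$.

First sort the points by the set $S=\{e:t_e=0\}$. Use coordinates $(1:0)$ on $S$ and $(a_e:1)$ elsewhere. Then $P$ becomes $\Psi_{G\setminus S}$.

Next sort them by the set $S=\{e:s_e=0\}$. Use coordinates $(0:1)$ on $S$ and $(1:a_e)$ elsewhere. Then $P$ becomes $\Phi_{G/S}$ if $S$ is acyclic, and $0$ otherwise. Here contraction keeps all loops and parallel edges.

Therefore
$$
\sum_{S\subseteq E}N(\Psi_{G\setminus S})=\sum_{S\subseteq E\text{ acyclic}}N(\Phi_{G/S}). \tag{4}
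$$
By the matrix-tree theorem, each nonzero polynomial in (4) is the determinant of a symmetric matrix of linear forms, of size $d=n-|S|$, in $m=2n-|S|$ variables. We have $m-d=n\ge3$ and $m-2d=|S|$. By Lemma 3, every term with $S\neq\varnothing$ is divisible by $q^3$. The two remaining terms are $N(\Psi_G)$ and $N(\Phi_G)$. ∎

## 4. Proof of the Theorem

Since $K$ is connected, it suffices to treat adjacent $v$ and $w$. Put $n=|V(K)|-2$. As $K$ is simple and 4-regular, $n\ge3$. Each of $K-v$ and $K-w$ has $n+1$ vertices and $2n$ edges. Propositions 4 and 1 give
$$
N(\Psi_{K-v})\equiv N(\Phi_{K-v})\equiv N(\Phi_{K-w})\equiv N(\Psi_{K-w})\pmod{q^3}.
$$
Subtracting from $q^{2n}$ gives $[\Psi_{K-v}]_q\equiv[\Psi_{K-w}]_q\pmod{q^3}$. Dividing by $q^2$ proves the Theorem. ∎

The main theorem of [Y] is the case in which $q=2$ and $|V(K)|$ is odd.

## 5. Remarks and attribution

1. The divisibility of $[\Psi_{K-v}]_q$ by $q^2$ need not be quoted. It follows from the proof of Lemma 3 with $d=n$ and $m=2n$.

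2. For adjacent $v,w$ with $A\ne B$, congruence (3) and Proposition 4 give a formula that is visibly symmetric in $v$ and $w$:
$$
c_2^{(q)}(K-v)\equiv\frac{(-1)^n}{q^2}\sum_{M\in\mathcal M}q^{\,3-\operatorname{rank}\,(M^{-1})_{A,B}}\pmod q .
$$

3. Counting invertible symmetric matrices supported on a graph goes back, in this subject, to Stanley [St] and to Belkale and Brosnan [BB]. Lemma 2 is a variant of MacWilliams's bordering argument, as presented in [St, §4]. The weights in Lemma 3 are the Möbius function of the lattice of subspaces.

4. Comparing $\Psi$ with $\Phi$ by sorting points according to their zero coordinates appears in [St, §2] and in work of Doryn [D]. Doryn proved Proposition 4 under an extra hypothesis, called duality admissibility, which he conjectured always holds. The proof above does not assume it.
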